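# Counting maps of large genus, and the hyperbolic Brownian plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asymptotic equivalent for the number of rooted maps with $v$ vertices, $f$ faces and genus $g\to\infty$, uniformly in $v,f\ge\varepsilon g$, and likewise for triangulations. For triangulations of genus proportional to their size, the count was known only up to a subexponential factor. We deduce that uniform triangulations of size $m$ and genus $1\ll g\ll m$ converge at scale $(m/g)^{1/4}$ to the hyperbolic Brownian plane. We also prove the conjecture of Curien, Kortchemski and Marzouk on the mesoscopic limit of sparse maps with arbitrary topology.

## 1. Introduction

Maps are rooted and orientable, and may have loops and multiple edges. Let $M(v,f,g)$ count maps with $v$ vertices, $f$ faces and genus $g$. They have $n=v+f+2g-2$ edges. Let $\tau(m,g)$ count triangulations of genus $g$ with $2m$ faces, and let $T_{m,g}$ be a uniform one.

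### Previous results

Asymptotic equivalents are known for fixed genus [BC, BCR], for maps with one face [ACCR, CKM, EFLW], and for triangulations with logarithmically many vertices [Gao]. When $g/m\to\theta$, the best general estimate is due to Budzinski and Louf [BL]:
$$\tau(m,g)=m^{2g}e^{c(\theta)m+o(m)},\qquad c(0)=\log(12\sqrt3),\quad c(1/2)=\log(6/e).\tag{1.1}$$
For $\theta<1/2$, they also prove that $T_{m,g}$ converges locally to a planar stochastic hyperbolic triangulation $\mathbb T_{\lambda(\theta)}$. Later work treats ratios in the genus [Lo], boundaries and typical distances [Li]. Uniform asymptotics for the analogous Weil–Petersson volumes were recently obtained in [W+].

Budzinski [B] constructed the hyperbolic Brownian plane $\mathcal P^h$ as the scaling limit of the infinite triangulations $\mathbb T_\lambda$ as $\lambda\to\lambda_c=1/(12\sqrt3)$. To our knowledge it has not been obtained from uniform finite maps.

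Curien, Kortchemski and Marzouk [CKM] found the mesoscopic limit of sparse maps ($1\ll f+2g\ll n$) when $g=0$ or $f=1$. They conjectured the answer in general.

### New results

Let $\mathcal D$ be the set of points
$$x=p(1-p-2q),\quad y=q(1-2p-q),\qquad p,q>0,\quad 2p+2q+2\sqrt{pq}<1 .$$
On $\mathcal D$ put
$$s=p+q,\quad u=1-2s,\quad P=pq,\quad h=P/u^2,\quad d=1-4h,\quad \Delta=u^2d,\quad w=P(1-s),$$
$$\ell_1=\log\frac{1-2q+\sqrt\Delta}{1-2q-\sqrt\Delta},\qquad \ell_2=\log\frac{1-2p+\sqrt\Delta}{1-2p-\sqrt\Delta},\qquad \mathcal A=\frac{\sqrt\Delta}2-x\ell_1-y\ell_2 .$$

**Theorem 1.** *There is a unique $(x,y)\in\mathcal D$ with $v=2gx\ell_1/\mathcal A$ and $f=2gy\ell_2/\mathcal A$. Let $H$ be the Hessian of $-\log\mathcal A$ in $(\log x,\log y)$ at this point. For every $\varepsilon>0$, as $g\to\infty$, uniformly in $v,f\ge\varepsilon g$,*
$$M(v,f,g)\sim\frac{\Gamma(2g-\frac32)}{(2\pi)^{5/2}\,n\sqrt{\det H}}\;\frac{w^{1/2}}{\Delta^{1/4}}\;\mathcal A^{\frac12-2g}\,x^{-v}y^{-f}.$$

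For $h\in(0,\frac14)$ and $d=1-4h$, put
$$\lambda=\frac h{(1+8h)^{3/2}},\qquad \ell=\log\frac{1+\sqrt d}{1-\sqrt d},\qquad A=\frac16\sqrt{\frac d{1+8h}}-\lambda\ell,\qquad H_\triangle=-(\lambda\partial_\lambda)^2\log A .$$

**Theorem 2.** *Let $f=m+2-2g$, and define $h$ by*
$$\frac f{m+2}=\frac{6h\ell}{(1+8h)\sqrt d},\qquad\text{equivalently } f=2g\lambda\ell/A.\tag{1.2}$$
*As $g\to\infty$, uniformly in $g\le(\frac12-\varepsilon)m$,*
$$\tau(m,g)\sim\frac{\Gamma(2g-1)}{12\pi^2\,m\sqrt{H_\triangle}}\;\frac{\sqrt h}{(d(1+8h))^{1/4}}\;A^{\frac12-2g}\lambda^{-f}.$$

**Theorem 3.** *Let $g\to\infty$ and $g/m\to0$. Put $N=(4m/15g)^{1/4}$ and take $\lambda$ from (1.2). For every $r>0$, the total variation distance between the balls of radius $rN$ in $T_{m,g}$ and in $\mathbb T_\lambda$ tends to $0$. Consequently, giving mass $1/(3N^4)$ to each vertex,*
$$N^{-1}T_{m,g}\longrightarrow\mathcal P^h$$
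*in law for the local Gromov–Hausdorff–Prokhorov topology.*

Let $\mathbb K_\theta$ be the dual of $\mathbb T_{\lambda(\theta)}$ for $\theta<\frac12$, and the three-regular tree for $\theta=\frac12$. Let $\mathfrak F_\theta$ be the space built from $\mathbb K_\theta$ as in [CKM, §6], by modifying the root and replacing the edges by independent bipointed Brownian trees.

**Theorem 4.** *Suppose $1\ll f+2g\ll n$ and $g/(f+2g)\to\theta\in[0,\frac12]$. The kernel of a uniform map with $n$ edges, $f$ faces and genus $g$ converges locally to $\mathbb K_\theta$. The map itself, rescaled by $\sqrt{(f+2g)/n}$, converges in law to $\mathfrak F_\theta$ for the local pointed Gromov–Hausdorff topology.*

All four theorems rest on the following estimate. Write
$$a_g(x,y)=\sum_{v,f}(2n+1)M(v,f,g)x^vy^f,\qquad \Gamma^*(X)=\frac{\Gamma(X)}{\sqrt{2\pi/X}\,(X/e)^X}.$$

**Theorem 5.** *As $g\to\infty$, uniformly on all of $\mathcal D$,*
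$$a_g=\big(1+O(1/g)\big)\frac{\Gamma(2g-\frac12)}{\sqrt{2\pi^3}}\,\frac{w^{1/2}\,\Delta^{-1/4}\,\mathcal A^{\frac12-2g}}{\Gamma^*(2gx/\mathcal A)\,\Gamma^*(2gy/\mathcal A)}.\tag{1.3}$$

We do not extract individual coefficients when $\min(v,f)=o(g)$.

**Method and credits.** We read the Carrell–Chapuy recurrence backwards. It expresses $a_{g-1}$ as a positive operator applied to $a_g$, minus a nonnegative quadratic term. Information at infinite genus, obtained from characters, therefore gives a sharp upper bound. That bound controls the quadratic term and yields the lower bound.

The comparison function is a WKB, or instanton, ansatz of the kind used in physics [MSW]. The character method goes back to [Gam, CP]. Coefficient extraction through a positive factor is also used in [W+]. The peeling arguments follow Angel and Budd; see [CLG, Bu].

We use $\lesssim$ and $\asymp$ for bounds up to constant factors.

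## 2. Preliminaries

Let $E=x\partial_x+y\partial_y$ and $D=E+t\partial_t$. Put
$$\mathbf M=\sum M(v,f,g)x^vy^ft^{2g},\qquad \mathbf a=(2D-3)\mathbf M=\sum_g a_gt^{2g},\qquad \mathbf w=(D-1)\mathbf M.$$
The recurrence of Carrell and Chapuy [CC, Corollary 3] reads
$$\mathbf w=xy+2(x+y)\mathbf a+3\mathbf a^2+t^2(2D-1)(D-1)\mathbf a.\tag{2.1}$$

The functions $p,q$ are power series in $x,y$ with nonnegative coefficients, convergent on $\mathcal D$. The Jacobian of $(p,q)\mapsto(x,y)$ is $\Delta$, and direct calculation gives
$$\Delta=1-4(x+y)-12P,\quad EP=P+\frac w\Delta,\quad Ew=\Big(\frac32+\frac1{2\Delta}\Big)w,\quad Es=\frac{(1-s)(u-\Delta)}{2\Delta}.\tag{2.2}$$
At $t=0$ we have the classical planar solution $\mathbf M=uP$, $\mathbf a=P$, $\mathbf w=w$. With the operator $n_g=E+2g-2$, equation (2.1) gives, for $g\ge1$,
$$\big(\Delta+(2n_g+1)^{-1}\big)a_g=(2n_g-1)(2n_g-2)a_{g-1}+6\sum_{i=1}^{g-1}a_ia_{g-i}.\tag{2.3}$$

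Differentiation gives $E\ell_1=\frac12\partial_x\sqrt\Delta$ and $E\ell_2=\frac12\partial_y\sqrt\Delta$. Hence $(E-1)\mathcal A=-\sqrt\Delta/2$. Let $r>0$ be the time at which $(e^zx,e^zy)$ leaves $\mathcal D$. There $\Delta,\ell_1,\ell_2$ vanish, so
$$\mathcal A=\frac12\int_0^r\sqrt{\Delta(e^zx,e^zy)}\,e^{-z}\,dz,\qquad \partial_x\mathcal A=-\ell_1,\qquad \partial_y\mathcal A=-\ell_2 .$$
Since $\Delta(e^zx,e^zy)$ is concave and decreasing in $z$, we get
$$\mathcal A\asymp\sqrt\Delta\,\min(r,1),\qquad \mathcal A\le\tfrac12.\tag{2.4}$$

Set $\rho=2\mathcal A/\sqrt\Delta$. Write $1-\Delta=\sum_{k\ge1}K_k$, where $K_k\ge0$ is homogeneous of degree $k$. Then $\Delta=\sum K_k(e^{kr}-1)$, and therefore
$$\rho\le1-e^{-r}\le\Delta,\qquad |E^j\Delta|\le j!\,\Delta\rho^{-j},\qquad E\log\mathcal A=1-\frac1\rho,\qquad |E\rho|\lesssim1.\tag{2.5}$$
In particular, $\Delta$, $\mathcal A$ and $\rho$ change by bounded factors when $(x,y)$ is multiplied by $e^{c\rho}$, for a small absolute constant $c$.

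**Lemma 6.** *For each $g\ge1$ there is $C_g$ such that $a_g\le C_g\Delta\mathcal A^{-2g}$ on $\mathcal D$.*

*Proof.* By (2.3), $a_g$ is coefficientwise at most $\Delta^{-1}(4n_g^2a_{g-1}+6\sum a_ia_{g-i})$. Thus $a_1\le4E^2P/\Delta\lesssim\rho^{-2}=\Delta/(4\mathcal A^2)$. Every series $F$ with nonnegative coefficients satisfies $E^2F(x,y)\lesssim\rho^{-2}F(e^{c\rho}x,e^{c\rho}y)$. The lemma follows by induction. ∎

## 3. Proof of Theorem 5

For $c>0$, the operator $(E+c)^{-1}F=\int_0^1F(zx,zy)z^{c-1}dz$ preserves pointwise inequalities on $\mathcal D$. For $g\ge2$, so do
$$I_g=(2n_g+1)^{-1},\qquad J_g=\big((2n_g-1)(2n_g-2)\big)^{-1},\qquad L_g=J_g(\Delta+I_g).$$
Equation (2.3) becomes
$$a_{g-1}=L_ga_g-6J_g\sum_{i=1}^{g-1}a_ia_{g-i}.\tag{3.1}$$

### 3.1 Approximate solutions

Let $\Psi(X,Y)$ be one of the two functions
$$\frac1{\Gamma^*(X)\Gamma^*(Y)},\qquad \frac{\exp((X+Y)^{3/4})}{\Gamma^*(X)\Gamma^*(Y)}.$$
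Both are increasing. Define
$$\psi=\frac{t^{1/2}w^{1/2}e^{-\mathcal A/t}}{\sqrt{2\pi^3}\,\Delta^{1/4}}\,\Psi(x/t,y/t),\qquad \langle F\rangle_g=\int_0^\infty F\psi\,t^{-2g-1}dt .$$
Denote $\langle1\rangle_g$ by $\Omega_g$ for the first choice of $\Psi$, and by $\Omega_g^+$ for the second.

Without the factor $\Psi$, the variable $\mathcal A/t$ has a Gamma$(2g-\frac12)$ law under this integral. Monotonicity of $\Psi$ therefore gives, for $g\geq 2$ and $j=1,2$,
$$\langle t^j\rangle_g\lesssim(\mathcal A/g)^j\langle1\rangle_g,\qquad \Omega_g^+\gtrsim\exp\big((g(x+y)/\mathcal A)^{3/4}\big)\,\Omega_g.\tag{3.2}$$
The first two derivatives of $\log\Gamma^*(X)$ in $\log X$ are bounded. Hence $\Omega_g$ satisfies the estimate (1.3), and it suffices to prove $a_g=(1+O(1/g))\Omega_g$.

**Lemma 7.** *For large $g$, uniformly on $\mathcal D$, $L_g\Omega_g=(1+O(g^{-2}))\Omega_{g-1}$. The same holds for $\Omega^+$.*

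*Proof.* The operator $D$ annihilates $\Psi(x/t,y/t)$. By (2.2),
$$D\log\psi=\frac{\sqrt\Delta}{2t}+\sigma,\qquad \sigma=\frac54-\frac{E\Delta}{4\Delta}+\frac1{4\Delta}.$$
By (2.5), $|\sigma|\lesssim\rho^{-1}$ and $|E\sigma|\lesssim\rho^{-2}$. Expanding gives
$$t^2(2D-1)(2D-2)\psi=\Big(\Delta+\frac t{\sqrt\Delta}+O(t^2\rho^{-2})\Big)\psi,\qquad (2D-3)\frac{t\psi}{\sqrt\Delta}=\big(1+O(t/\mathcal A)\big)\psi .$$
Integration by parts against $t^{-2g-1}$ turns $D$ into $n_g+2$. Put $\mu_g=\langle t/\sqrt\Delta\rangle_g$. By (3.2),
$$(2n_g-1)(2n_g-2)\Omega_{g-1}=(1+O(g^{-2}))\Delta\Omega_g+\mu_g,\qquad (2n_g+1)\mu_g=(1+O(1/g))\Omega_g .$$
Positivity of $I_g$ gives $\mu_g=(1+O(1/g))I_g\Omega_g$. Also $\mu_g\lesssim\rho\,\Omega_g/g\le\Delta\Omega_g/g$. So the first right-hand side equals $(1+O(g^{-2}))(\Delta+I_g)\Omega_g$. Now apply $J_g$. The proof for $\Omega^+$ is identical. ∎

### 3.2 Normalisation at infinite genus

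**Lemma 8.** *Let $G\to\infty$, $x=X/4G$ and $y=Y/4G$. Uniformly in $0<X,Y\le2\log^2G$,*
$$\sum_{v+f\le\log^4G}(2n+1)M(v,f,G)x^vy^f\ \sim\ \frac{2\,(4G-5)!!\,(4G)^{X+Y}}{\Gamma(X)\Gamma(Y)}\ \sim\ \Omega_G(x,y).$$

*Proof.* The second equivalence follows by substituting
$$w\sim xy,\qquad \mathcal A=\tfrac12+x\log x-x+y\log y-y+O((x+y)^2)$$
into the right-hand side of (1.3).

For the first, let $z_n$ count possibly disconnected maps on $2n$ labelled half-edges, with weight $X^vY^f/(2n)!$. For a partition $\mu$, let $S_\mu(X)$ be the product over its boxes of $(X+\text{content})/\text{hook length}$. We have $X^{\#\text{cycles}}=\sum_\mu S_\mu(X)\chi_\mu$, so orthogonality of characters gives
$$z_n=(2n-1)!!\sum_{\mu\vdash2n}S_\mu(X)S_\mu(Y)\frac{\chi_\mu(2^n)}{\dim\mu}.$$
Allow complex $X,Y$ of modulus at most $B-1$, where $B=O(\log^2n)$ is an integer. Put $\Pi_k(X)=X\prod_{i=1}^{k-1}(1+X/i)$ and $\Pi=\Pi_{2n}$. We use four facts.

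1. The Fomin–Lulov bound [FL] gives $|\chi_\mu(2^n)|\lesssim n^{1/4}\sqrt{\dim\mu}$.
2. Cauchy's identity says $\sum_{\nu\vdash j}|S_\nu(X)|^2=\binom{|X|^2+j-1}j$. Hence $\sum_{\nu\vdash j}|S_\nu(X')S_\nu(Y')|\le\beta_j:=\min(B^{2j},(j+1)^{B^2})$ when $|X'|,|Y'|\le B$.
3. If $\nu\vdash j$ is $\mu$ without its first row, then $|S_\mu(X)|\le\Pi(|X|)\,|S_\nu(X-1)|/\mu_1$.
4. For $i\le\min(j,\mu_1)$, we have $\dim\mu\ge\binom{\mu_1}i$. To see this, keep only $i$ boxes below the first row, put $1,\dots,i$ in the first row, and choose which remaining entries go below.

Transposition replaces $S_\mu(X)$ by $S_\mu(-X)$, so we may assume that the first row is at least as long as the first column. Then $\mu_1=2n-j\ge\sqrt{2n}$. The partitions other than the single row and single column thus contribute to the sum at most
$$Cn^{1/4}\,\Pi(|X|)\Pi(|Y|)\sum_{j=1}^{2n-\sqrt{2n}}\frac{\beta_j}{(2n-j)^2}\binom{2n-j}{\min(j,\lfloor\sqrt n/2\rfloor)}^{-1/2}\lesssim n^{-11/5}\,\Pi(|X|)\Pi(|Y|).$$
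Disconnected maps contribute to $z_n$ at most $\sum_{k\le n/2}z_kz_{n-k}$, evaluated at $|X|,|Y|$. We have $z_k\le(2k-1)!!\,\beta_{2k}$. So, relative to $(2n-1)!!\,n^{-2}\Pi(|X|)\Pi(|Y|)$, this contribution is $O\big(\sum_{k\le n/2}\beta_{2k}/\binom nk\big)=O(B^4/n)$. The polynomial counting rooted connected maps with $n$ edges is therefore
$$\frac{(2n-1)!!}{2n}\Big(\Pi(X)\Pi(Y)+(-1)^n\Pi(-X)\Pi(-Y)+O\big(n^{-1/5}\Pi(|X|)\Pi(|Y|)\big)\Big).$$

Extract the coefficient of $X^vY^f$ by Cauchy's formula, with $n=2G-2+v+f$. The two main terms contribute equally. The errors remain negligible when summed over the $O(\log^8G)$ pairs $(v,f)$. Moreover $(2n-1)!!\sim(4G-5)!!\,(4G)^{v+f}$.

Finally, $\Pi_k$ increases coefficientwise in $k$, so $\Pi_{2n}$ lies between $\Pi_{4G}$ and $\Pi_{4G+2\lceil\log^4G\rceil}$. For positive $X$, both are asymptotic to $(4G)^X/\Gamma(X)$. Evaluating at $(2X,2Y)$ shows that the terms of $\Pi_k(X)\Pi_k(Y)$ of degree above $\log^4G$ are negligible. ∎

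### 3.3 The upper bound

Fix a large $g$, and let $b_g$ be any finite partial sum of the series $a_g$. For $G>g$, define power series $b_G$ by
$$(\Delta+I_G)b_G=(2n_G-1)(2n_G-2)b_{G-1}.$$
This is (2.3) without the quadratic term. Coefficientwise, $0\le b_G\le a_G$ and $b_G\le4\Delta^{-1}n_G^2b_{G-1}$.

We first need a crude bound. The inequality $k^2\le(2/e\delta)^2e^{\delta k}$, with $\delta=\rho/G$, gives
$$b_G(x,y)\le(2G/\mathcal A)^2e^{2\rho-2}\,b_{G-1}(e^\delta x,e^\delta y).$$
By (2.5) and the estimate (1.3) for $\Omega$,
$$\Omega_{G-1}(e^\delta x,e^\delta y)=e^{2-2\rho+O(1/G)}\Omega_{G-1}(x,y),\qquad \Omega_G=(1+O(1/G))(2G/\mathcal A)^2\Omega_{G-1}.$$
So $\sup_{\mathcal D}b_G/\Omega_G$ grows by at most a factor $1+O(1/G)$ at each step. It is finite initially, because $b_g/(xy)$ is bounded above and $\Omega_g/(xy)$ is bounded below. Hence
$$b_G\le C'G^{C}\,\Omega_G,\tag{3.3}$$
where $C'$ depends on $b_g$.

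If $2G(x+y)/\mathcal A>\log^2G$, then (3.2) and (3.3) give $b_G=o(\Omega_G^+)$. Otherwise Lemma 8 applies. In that case the terms of $b_G$ of degree above $\log^4G$ sum to at most
$$2^{-\log^4G}\,b_G(2x,2y)\le2^{-\log^4G}e^{O(\log^3G)}\,\Omega_G(x,y).$$
The other terms sum to at most $(1+o(1))\Omega_G$. Thus, uniformly on $\mathcal D$,
$$b_G\le(1+o(1))\Omega_G+o(1)\Omega_G^+ .$$
Apply $L_{g+1}\cdots L_G$, which sends $b_G$ to $b_g$, and let $G\to\infty$. Lemma 7 gives $b_g\le(1+C/g)\Omega_g$ with $C$ absolute. Since the partial sum was arbitrary, $a_g\le(1+C/g)\Omega_g$.

### 3.4 The lower bound

By (2.2) and (2.5), $w\le\Delta\,EP\lesssim\Delta^2/\rho$. So $(w\mathcal A)^{1/2}\Delta^{-1/4}\lesssim\Delta$. With the upper bound and Lemma 6, this gives
$$a_i\lesssim\Gamma(2i-\tfrac12)\,\Delta\,\mathcal A^{-2i}\qquad\text{for all }i\ge1.\tag{3.4}$$
We also use the elementary estimate
$$\sum_{i=1}^{j-1}\Gamma(2i-\tfrac12)\,\Gamma(2j-2i-\tfrac12)\lesssim\Gamma(2j-\tfrac52).\tag{3.5}$$
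In each product $a_ia_{j-i}$, bound the factor of smaller genus by (3.4) and the other by §3.3. For large $j$ this gives $\sum_ia_ia_{j-i}\lesssim j^{-2}\Delta\Omega_j$. By (3.1) and Lemma 7,
$$a_{j-1}\ge L_ja_j-Cj^{-2}\Omega_{j-1}.$$
Lemma 8 and (3.2) give $a_G\ge(1-o(1))\Omega_G-o(1)\Omega_G^+$ uniformly on $\mathcal D$. Iterate from $G$ down to $g$ and let $G\to\infty$. We obtain $a_g\ge(1-C/g)\Omega_g$, which proves Theorem 5. ∎

## 4. Extracting coefficients

### 4.1 A positive factor

Let $\mathcal C_k=\Delta^{-k/2}\,\mathbb R_{\ge0}[[x,y]]$. These cones decrease with $k$, are stable under $E$, and satisfy $\mathcal C_j\mathcal C_k\subset\mathcal C_{j+k}$.

**Lemma 9.** *$a_g\in\mathcal C_g$.*

*Proof.* Consider
$$Q=\mathbf w^2-\mathbf a(\mathbf a+x)(\mathbf a+y)-t^2\big((D-1)\mathbf a\big)^2 .$$
Equation (2.1) and the identity $(2D-3)\mathbf w=(D-1)\mathbf a$ give $(D-3)Q=0$. All monomials of $Q$ have degree at least $4$, so $Q=0$.

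Write $\mathbf a=xy\,e^{\phi}$, $\mathbf w=(1-\mathbf s)\mathbf a$ and $\eta=1+D\phi$. Divide (2.1) by $\mathbf a$ and the relation $Q=0$ by $\mathbf a^2$. Rearranging gives
$$e^{-\phi}=1-Z,\qquad Z:=\mathbf s+2(x+y)+3\mathbf a+t^2(2D\eta+2\eta^2+\eta),$$
$$\mathbf s=\mathbf s^2+x+y+2\mathbf a+t^2(2D\eta+\eta^2+\eta).$$
Let the subscript $i$ denote the coefficient of $t^{2i}$. Expand
$$\phi-\phi_0=-\log\big(1-e^{\phi_0}(Z-Z_0)\big),\qquad \mathbf a=Pe^{\phi-\phi_0},$$
where $e^{\phi_0}=P/(xy)\in\mathcal C_0$. For $g\ge1$ we obtain
$$e^{-\phi_0}\phi_g=s_g+3P\phi_g+U_g,\qquad us_g=2P\phi_g+V_g .$$
Here $U_g,V_g$ are sums, with coefficients in $\mathcal C_0$, of products of total weight $g$. The factors are $s_i,\phi_i$ for $1\le i<g$, of weight $i$, and $\eta_i,E\eta_i$ for $0\le i<g$, of weight $i+1$ or, inside $\eta^2$, at most $i+1$.

Since $e^{-\phi_0}=(1-s)u+P$, solving the system gives
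$$\phi_g=\frac u\Delta\cdot\frac{U_g+V_g/u}{1-s},\qquad s_g=\frac{2P\phi_g+V_g}u .$$
The series $1/u$, $1/(1-s)$ and $h$ lie in $\mathcal C_0$. Hence $u/\Delta=\Delta^{-1/2}(1-4h)^{-1/2}$ and $\eta_0=(1+u)/(2\Delta)$ lie in $\mathcal C_1$. By induction, $U_g,V_g,s_g\in\mathcal C_g$ and $\phi_g,\eta_g\in\mathcal C_{g+1}$. The lemma follows from $\mathbf a=Pe^{\phi-\phi_0}$. ∎

### 4.2 The saddle point

The function $-2g\log\mathcal A-v\log x-f\log y$ tends to $+\infty$ at the boundary of $\mathcal D$. Its minimiser solves the equations of Theorem 1. Uniqueness will follow from the strict convexity proved in §4.4. By symmetry assume $x\ge y$, so that $p\ge q$.

We claim that $f\ge\varepsilon g$ forces $h\ge h_0(\varepsilon)>0$. While $h\le\frac15$, (2.2) gives $|E\log u|+|E\log h|\lesssim u^{-2}$. So if $h\le\frac18$, then $r\gtrsim u^2$ and $\mathcal A\gtrsim u^3$. Also $y\le2qu$ and $\ell_2\le\log(8u^2/q)$. Finally $q/u^2\lesssim\sqrt h$, as one sees by separating $p\ge\frac18$ from $p<\frac18$. Hence $y\ell_2/\mathcal A\to0$ as $h\to0$, which proves the claim.

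From now on $h\ge h_0$, and constants may depend on $h_0$. Then $p\asymp x\asymp1$ and $y\asymp u^3$. We have the identities
$$b^2:=1-4(x+y)=u^2(1+8h),\qquad 2xy=hu^3(1+u+2hu).\tag{4.1}$$
On the critical curve $h=\frac14$ they give $2xy=\Lambda(b):=\lambda_cb^3(1+\sqrt3\,b/2)$. We measure the distance to this curve by
$$R=\log\frac{\Lambda(b)}{2xy}=\log\left[\frac{\lambda_c(1+8h)^{3/2}}h\cdot\frac{1+\frac u2\sqrt{3(1+8h)}}{1+u+2hu}\right].\tag{4.2}$$
At fixed $b$,
$$\partial_hR=-\frac{d\,(1+u)}{h(1+8h)(1+u+2hu)}.$$
So $R/d^2$ is positive and analytic on the compact closure of the range of $(u,h)$. We may therefore use $(b,\sqrt R)$ as analytic coordinates there.

Along a ray, $-ER\asymp b^{-2}$. Also $b$ decreases while $xy\asymp b^3$ increases, so $b$ keeps its order of magnitude. Thus $r\asymp u^2d^2$, and $\mathcal A\asymp u^3d^{5/2}$ by (2.4). The formulas
$$\ell_1=2\operatorname{artanh}\frac{u\sqrt d}{u+2p},\qquad \ell_2=2\operatorname{artanh}\frac{\sqrt d}{1+2hu/p}$$
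show that $\mathcal A/\sqrt d$ is analytic in $(u,h)$ on the same compact set. At $p=q$ this uses the symmetry of $\mathcal A$ in $p,q$. Hence $\mathcal A/(u^3d^{5/2})$ is positive and analytic.

For $\xi=(\alpha,\beta)\in\mathbb C^2$, consider the point $(xe^\alpha,ye^\beta)$. Define the norms
$$|\xi|_0^2=u^{-4}|\alpha|^2+|\beta|^2,\qquad \|\xi\|^2=\frac{|\nabla R\cdot\xi|^2}{R^2}+\frac{|\xi|_0^2}R,$$
where $\nabla=(x\partial_x,y\partial_y)$. By (4.1) and (4.2), $\log b$ and $R$ are analytic with bounded variation on a ball $|\xi|_0\le c$. By Taylor's formula, $\log b$ and $\log R$ vary by $O(c)$ on $\|\xi\|\le c$. We conclude:

(∗) *On a complex ball $\|\xi\|\le c$, the functions $\log\mathcal A$, $\log\Delta$ and $\log w$ are analytic and vary by $O(1)$.*

### 4.3 A Fourier bound

**Lemma 10.** *For $\xi\in[-\pi,\pi]^2$, let a prime denote evaluation of a power series at $(xe^{i\alpha},ye^{i\beta})$. Define $\epsilon\ge0$ by $1+\epsilon^2=|\Delta'/\Delta|^2$. Then $\|\xi\|\lesssim\epsilon(1+\epsilon)^3$.*

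*Proof.* The series $1-u$ and $1-d$ have nonnegative coefficients, so $\Re u'\ge u$ and $\Re d'\ge d$. Since $\Delta'=u'^2d'$, it follows that
$$|u'-u|\le\epsilon u,\quad 0\le\Re u'-u\le\epsilon^2u,\quad |d'-d|\le\epsilon d,\quad 0\le\Re d'-d\le\epsilon^2d.\tag{4.3}$$
We also have
$$b'^2-b^2=4x(1-e^{i\alpha})+4y(1-e^{i\beta}).\tag{4.4}$$
Fix a small constant $c_1>0$.

*Case $d\epsilon\ge c_1$.* By (4.1) and (4.3), $|b'^2|\lesssim u^2(1+\epsilon)^2$. So (4.4) gives $|\xi|_0\lesssim(1+\epsilon)^2$. Also $1/R\lesssim\epsilon^2$. The result follows from $\|\xi\|\lesssim|\xi|_0/R$.

*Case $d\epsilon<c_1$.* The last expression in (4.2) is $d^2$ times a function analytic for $\Re u\ge0$, $|u|\le2$, and $h$ within $c_1$ of its real range. Let $R'$ be its value at $(u',h')$. Expand to second order and use (4.3). The first derivatives are real, so
$$|R'-R|\lesssim d^2\epsilon(1+\epsilon),\qquad |\Re R'-R|\lesssim d^2\epsilon^2.\tag{4.5}$$
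By (4.4), $\Re b'^2\ge b^2$. The number $b'=u'\sqrt{1+8h'}$ has argument smaller than $3\pi/4$ in modulus. It is therefore the principal root of $b'^2$, and $\Re b'\ge b$. Hence
$$\Re R'-R=\log|\Lambda(b')/\Lambda(b)|\ge3\log|b'/b| .$$
Together with (4.5), this gives $b^2\le\Re b'^2\le|b'^2|\le b^2(1+O(d^2\epsilon^2))$. Thus $|b'^2-b^2|\lesssim u^2d\epsilon$, and the real part of (4.4) gives $|\alpha|\lesssim d\epsilon$.

Next, $e^{i(\alpha+\beta)}=e^{R-R'}\Lambda(b')/\Lambda(b)=1+O(d\epsilon)$, so $|\beta|\lesssim d\epsilon$. Returning to (4.4) gives $|\alpha|\lesssim u^2d\epsilon$. Thus $|\xi|_0\lesssim d\epsilon$, which is small. Taylor's formula now gives
$$|\nabla R\cdot\xi|\le|R'-R|+O(|\xi|_0^2)\lesssim d^2\epsilon(1+\epsilon).$$
Since $R\asymp d^2$, the lemma follows. ∎

### 4.4 Proof of Theorem 1

Let $(\mathsf V,\mathsf F)$ take the value $(v,f)$ with probability $(2n+1)M(v,f,g)x^vy^f/a_g(x,y)$. By Lemmas 9 and 10, for $\xi\in[-\pi,\pi]^2$,
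$$\big|\mathbb E\,e^{i(\alpha\mathsf V+\beta\mathsf F)}\big|\le|\Delta/\Delta'|^{g/2}\le(1+c\|\xi\|^2)^{-g/16}.\tag{4.6}$$
The factors $\Gamma^*$ in (1.3) tend to $1$, because $x\ge y\gtrsim\mathcal A$. By (∗) and Cauchy's estimates, the second and third derivatives of $\log\mathcal A$ are bounded in the norm $\|\cdot\|$. So for real $\xi$ with $\|\xi\|=O(g^{-1/2})$, Theorem 5 gives
$$\log\mathbb E\,e^{\alpha\mathsf V+\beta\mathsf F}=-2g\,\nabla\log\mathcal A\cdot\xi+g\,\xi^{\!\top}\!H\xi+o(1).$$
This is a central limit theorem with covariance $2gH$. Comparison with (4.6) shows that $\xi^{\!\top}\!H\xi\asymp\|\xi\|^2$. In particular $-\log\mathcal A$ is strictly convex in logarithmic coordinates.

Choose linear coordinates in which $\sqrt g\,\|\cdot\|$ is the Euclidean norm. Then (4.6) provides a fixed integrable majorant. Fourier inversion and dominated convergence give the Gaussian local limit theorem along every sequence of parameters, and hence uniformly. At the saddle point,
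$$\mathbb P\big((\mathsf V,\mathsf F)=(v,f)\big)\sim\frac1{4\pi g\sqrt{\det H}} .$$
Combining this with (1.3) proves Theorem 1. ∎

### 4.5 Proof of Theorem 2

Let $F_g(\lambda)=\sum_m(3m+2)\tau(m,g)\lambda^{m+2-2g}$. The number of maps with $n$ edges and a given kernel with $k$ edges is $\sum_c\binom ck\binom{2n}{n+c}$ [CKM, §2.1]. For fixed $f,g$ and $n\to\infty$, trivalent kernels therefore dominate. They are dual to triangulations with $m=f+2g-2$, and have $k=3m$ edges. Approximating the sum by a Gaussian integral gives
$$M(v,f,g)\sim\tau(m,g)\,4^nn^{k/2}\,\frac{\Gamma(\frac{k+1}2)}{2\sqrt\pi\,k!}.$$

Fix $g$ and $h$, and let $u\to0$. By (4.1), $1-4x\sim b^2$ and $y\sim2\lambda b^3$. Summing over $n$ shows that
$$2^{2g-1}b^{6g-2}a_g\longrightarrow F_g(\lambda)$$
term by term in $f$. Also $\ell_2\to\ell$, and integrating $\partial_y\mathcal A=-\ell_2$ gives
$$\frac{\mathcal A}{2b^3}\longrightarrow\int_\lambda^{\lambda_c}\ell\,d\lambda=A .$$
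The bound (3.4), applied at a slightly larger $y$, dominates the sum over $f$. So (1.3) and (3.4) pass to the limit. Since $A\asymp d^{5/2}$, they give, uniformly on $(0,\lambda_c)$,
$$F_g=\big(1+O(1/g)\big)\frac{\Gamma(2g-\frac12)\,\sqrt h\,A^{\frac12-2g}}{(2\pi)^{3/2}(d(1+8h))^{1/4}\,\Gamma^*(2g\lambda/A)},\tag{4.7}$$
$$F_i\lesssim\Gamma(2i-\tfrac12)\,A^{\frac25-2i}\qquad(i\ge1).\tag{4.8}$$

In this limit $R=\log(\lambda_c/\lambda)$. For $h\ge h_0$, (4.6) with $\alpha=0$ becomes
$$|F_g(\lambda e^{i\beta})|\le(1+c\beta^2/R^2)^{-g/16}F_g(\lambda).$$
The right-hand side of (1.2) increases from $0$ to $1$ [BL], so the hypothesis of Theorem 2 gives $h\ge h_0$. The argument of §4.4 now yields a local limit theorem for the terms of $F_g(\lambda)$. It is centred at $2g\lambda\ell/A$ and has variance $2gH_\triangle\asymp g/R^2$. Evaluating it at the centre proves Theorem 2. ∎

## 5. Proof of Theorem 3

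As $R\to0$ we have $\lambda\ell/A\sim5/(4R)$. So (1.2) gives
$$R\sim\frac{5g}{2m}=\frac2{3N^4},\qquad d\asymp N^{-2},\qquad A\asymp N^{-5}.$$

In this section $p$ denotes a perimeter. Let $Z_p^g(\lambda)$ count triangulations of genus $g$ with a rooted simple boundary of length $p$, with weight $\lambda$ per inner vertex. Define $Z^g_{p,p'}$ likewise, with two vertex-disjoint boundaries. Put $Z_p=Z_p^0$ and $\gamma=8+1/h$. We use the following results of [B] and [CLG].

**(a)** If $\mathfrak t$ is planar, with $|\mathfrak t|$ vertices and one simple hole of perimeter $p$, then $\mathbb P(\mathfrak t\subset\mathbb T_\lambda)=c_p\lambda^{|\mathfrak t|-1}$. Here
$$c_p=\gamma^{p-1}\hat c_p,\qquad \hat c_p=\sum_{i=0}^{p-1}\binom{2i}ih^i,\qquad c_p=\lambda c_{p+1}+2\sum_{i=0}^{p-1}Z_{i+1}c_{p-i}.$$

**(b)** The numbers $q_1=\lambda\gamma$ and $q_{-i}=2\gamma^{-i}Z_{i+1}$, for $i\ge0$, satisfy
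$$\sum_jq_jz^{-j}=1+\lambda\gamma z^{-1}(1-z)\sqrt{1-4hz}.$$
They form a probability law with mean $O(1/N)$, and $q_{-i}\asymp(1-d)^i(1+di)\,i^{-5/2}$ for $i\ge1$.

**(c)** When $p,k\to\infty$ with $p=O(\sqrt k)$,
$$[\lambda^k]Z_p\sim C\lambda_c^{-k}k^{-5/2}\,12^p\sqrt p\,e^{-2p^2/(3k)}.$$
The number of inner vertices of a critical Boltzmann triangulation of the $p$-gon has mean $O(p^2)$. Divided by $p^2$, it converges in law to a positive variable.

**(d)** If $R\sim2/(3N^4)$, then $N^{-1}\mathbb T_\lambda\to\mathcal P^h$. The perimeter and volume of the hull of radius $rN$, divided by $N^2$ and $N^4$, are tight in $(0,\infty)$. Indeed this holds for $\mathbb T_{\lambda_c}$, and the density between the two hull laws converges to a variable of mean one [B, Theorems 1 and 2].

Define
$$\nu_p(k)=\frac{\lambda^k\,[\lambda^k]Z_p^g}{c_p\,\lambda^{f-1}\tau(m,g)},\qquad\text{so that}\qquad \mathbb P(\mathfrak t\subset T_{m,g})=\nu_p(f-|\mathfrak t|)\,\mathbb P(\mathfrak t\subset\mathbb T_\lambda).$$
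We will prove that, for every fixed $K$,
$$\nu_p(f-j)\ge1-o(1)\quad\text{uniformly for } N^2/K\le p\le KN^2,\ \ 0\le j\le KN^4.\tag{5.1}$$

This implies the theorem. Let $\mathfrak t$ range over the possible hulls of radius $\lceil rN\rceil$ in $\mathbb T_\lambda$. On the event $\mathfrak t\subset T_{m,g}$, one recovers $\mathfrak t$ from the ball of that radius by adding its planar complementary components. These events are therefore disjoint. By (5.1) and (d), the two balls can be coupled to agree with probability $1-o(1)$. The scaling limit then follows from (d).

Below, constants may depend on $K$.

### Step 1: the peeling equation

Remove the triangle on the root edge of the boundary. For $g\ge1$ this gives
$$Z_p^g=\lambda Z_{p+1}^g+2\sum_{i=0}^{p-1}Z_{i+1}Z_{p-i}^g+S_p,\qquad S_p=\sum_{i=0}^{p-1}\Big(Z_{i+1,p-i}^{g-1}+\sum_{j=1}^{g-1}Z_{i+1}^jZ_{p-i}^{g-j}\Big).$$
By (a), the solution of this recursion in $p$ is
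$$Z_p^g=c_pZ_1^g-\lambda^{-1}\sum_{j=1}^{p-1}c_{p-j}S_j.\tag{5.2}$$
In particular $Z_p^g\le c_pZ_1^g$. The same argument, applied to each boundary in turn, gives $Z_{p,p'}^g\le c_pc_{p'}Z_{1,1}^g$.

The usual root transformation identifies a boundary of length one with a marked oriented edge [BL, §1.2]. It gives $Z_{1,1}^{g-1}\lesssim F_{g-1}$ and
$$\lambda Z_1^i=\sum_{m'}\tau(m',i)\lambda^{m'+2-2i}=\frac13\int_0^\infty F_i(\lambda e^{-z})\,e^{-(2i-4/3)z}\,dz .$$
Since $\ell$ decreases in $\lambda$, we have $A(\lambda e^{-z})\ge A(\lambda)(1+c\min(z,1)/R)$. So (4.8) yields
$$Z_1^i\lesssim\frac Ri\,\Gamma(2i-\tfrac12)\,A^{\frac25-2i}.\tag{5.3}$$
By (3.5) and (4.7),
$$Z_{1,1}^{g-1}+\sum_{j=1}^{g-1}Z_1^jZ_1^{g-j}\lesssim N^{-10}g^{-2}F_g .$$
For $p\lesssim N^2$ we have $c_p\asymp\gamma^p\sqrt p$. Hence
$$S_p\lesssim\gamma^pp^2N^{-10}g^{-2}F_g.\tag{5.4}$$

The local limit theorem of §4.5 has standard deviation of order $N^4\sqrt g$. Together with (5.3), it gives
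$$\lambda^f\tau(m,g)\asymp\frac{F_g}{N^8g^{3/2}},\qquad \sum_k\nu_1(k)\lesssim N^4\sqrt g,\qquad \sup_{|k-f|\le N^4g^{1/3}}|\nu_1(k)-1|\to0.\tag{5.5}$$

### Step 2: an averaged estimate

We show that the measures
$$N^{-4}\sum_k\nu_p(k)\,\delta_{(k-f)/N^4}\tag{5.6}$$
converge vaguely to Lebesgue measure, uniformly in $p\le2KN^2$.

If $|\lambda'|<\lambda_c$ and $|\lambda'-\lambda|=O(N^{-4})$, then $h(\lambda')=\frac14+O(N^{-2})$. Hence $|c_p(\lambda')|\lesssim c_p(\lambda)$. By Cauchy's estimates, the functions
$$\kappa_p(\vartheta)=c_p(\lambda e^{i\vartheta/N^4})/c_p(\lambda)$$
have derivatives of every order bounded on compact real intervals. Also $\kappa_p(0)=1$.

Identity (5.2) holds for complex $\lambda$. Put $\hat\nu_p(\vartheta)=N^{-4}\sum_k\nu_p(k)e^{i\vartheta(k-f)/N^4}$. For bounded $\vartheta$, (5.4) and (5.5) give
$$\hat\nu_p=\kappa_p\hat\nu_1+O\big(N^{-4}\cdot p^3N^{-10}g^{-2}\cdot N^8g^{3/2}\big)=\kappa_p\hat\nu_1+O(g^{-1/2}).$$

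Let $\varphi(z)=\int\hat\varphi(\vartheta)e^{i\vartheta z}d\vartheta$, with $\hat\varphi$ smooth and compactly supported. Define $\varphi_p$ by $\hat\varphi_p=\kappa_p\hat\varphi$. The functions $\varphi_p$ are bounded in the Schwartz space, and $\int\varphi_p=\int\varphi$. The integral of $\varphi$ against (5.6) equals
$$N^{-4}\sum_k\nu_1(k)\,\varphi_p\big((k-f)/N^4\big)+o(1),$$
which tends to $\int\varphi$ by (5.5). Apply this to $\varphi_0(z)e^{iaz}$, where $\varphi_0>0$ is one such function and $a\in\mathbb R$. Lévy's continuity theorem then gives vague convergence.

### Step 3: a pointwise estimate

Let $(\mathsf P_k,\mathsf U_k)$ be the following random walk, started at $(p,0)$.

- With probability $q_1$, its step is $(1,1)$.
- With probability $q_{-i}$, its step is $(-i,U)$, where $U$ is the number of inner vertices of a $\lambda$-Boltzmann triangulation of the $(i+1)$-gon.

Drop the nonnegative term $S_p$ from the peeling equation and iterate. For every finite stopping time $\zeta$ we get
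$$\hat c_p\,\nu_p(f-j)\ge\mathbb E\Big[\hat c_{\mathsf P_\zeta}\,\nu_{\mathsf P_\zeta}(f-j-\mathsf U_\zeta);\ \min_{k\le\zeta}\mathsf P_k\ge1\Big].\tag{5.7}$$

Fix a small $\eta>0$, and let $\zeta$ be the first step with $i\ge\eta N^2$. By (b), $\mathbb E\zeta\asymp\eta^{3/2}N^3$. The earlier steps of $\mathsf P$ have mean $O(\eta^{-1/2}N^{-1})$ and variance $O(\eta^{1/2}N)$. By (c), the earlier steps of $\mathsf U$ have mean $O(\eta^{1/2}N)$. Up to and including time $\zeta$, the displacements of $\mathsf P$ and $\mathsf U$ are therefore $O(\eta N^2)$ and $O(\eta^2N^4)$ in probability.

Given $\varepsilon>0$, we can thus choose $\eta$ so that the following hold with probability at least $1-\varepsilon$: the walk $\mathsf P$ stays in $[1,2KN^2]$, $\mathsf U_\zeta\le N^4$, and $\hat c_{\mathsf P_\zeta}\ge(1-\varepsilon)\hat c_p$.

Now condition on everything except the last increment $U$. By (c), $U/N^4$ is tight in $(0,\infty)$. Moreover $N^4\,\mathbb P(U=k)$ is asymptotic, on compact ranges of $k/N^4$ in $(0,\infty)$, to a member of a bounded equicontinuous family of functions of $k/N^4$. By Step 2, the conditional mean of $\nu_{\mathsf P_\zeta}(f-j-\mathsf U_\zeta)$ is therefore at least $1-o(1)$.

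So (5.7) gives $\nu_p(f-j)\ge1-2\varepsilon-o(1)$. This proves (5.1) and Theorem 3. ∎

## 6. Proof of Theorem 4

We need an exponential strengthening of the local limit theorem of [BL]. The planar case is due to Budzinski [B2].

**Proposition 11.** *Let $g\ge1$, $m\to\infty$ and $g/m\to\theta\in[0,\frac12]$. For all $r$ and $\varepsilon>0$ there is $c>0$ with the following property. For large $m$, with probability at least $1-e^{-cm}$, the empirical law of the $r$-balls around the oriented edges of the dual of $T_{m,g}$ is within $\varepsilon$ of the law of the $r$-ball of $\mathbb K_\theta$.*

*Proof.* Write $T=T_{m,g}$ and $f=m+2-2g$. By passing to subsequences, assume that $g$ is bounded or tends to infinity. We choose $\lambda_*$ such that
$$\Gamma(2g)A(\lambda_*)^{-2g}\le e^{o(m)}\,\tau(m,g)\,\lambda_*^f.\tag{6.1}$$
If $g\to\infty$ and $\theta<\frac12$, take the value from (1.2) and use Theorem 2. If $g$ is bounded, take $\lambda_*=\lambda_c(1-1/m)$. If $\theta=\frac12$, take $\lambda_*=\max(f/g,1/\log m)$. In the last two cases (6.1) follows from (1.1). For $\theta<\frac12$ we have $\lambda_*\to\lambda(\theta)$.

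For a small fixed $\eta>0$, put $k=\lfloor\eta m\rfloor$ and $\lambda=\lambda_*e^{-k/m}$.

**Step 1: there are few short essential cycles.** Call a simple dual cycle *essential* if it does not bound a disc containing fewer than $L$ vertices of $T$. Given $J$ and $\varepsilon$, we show that for large $L$ it is exponentially unlikely that there are $\varepsilon m$ disjoint essential cycles of length at most $J$.

Cut along $k$ such cycles, triangulate the cut faces, and cap each boundary with a new vertex. This adds $O(Jk)$ vertices. The pieces are closed triangulations with one marked oriented edge per boundary. By (4.8), pieces of genus $i$ with $j$ marks have total $\lambda$-weight at most
$$\sum_{m'}\tau(m',i)(6m')^{j-1}\lambda^{m'+2-2i}\le(j-1)!\,(C/\eta)^j\cdot\begin{cases}e^{2\eta i}\,\Gamma(2i-\frac12)A(\lambda_*)^{-2i},&i\ge1,\\ 1,&i=0.\end{cases}$$
For $(i,j)=(0,2)$, the weight is at most an absolute constant.

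The pieces are the vertices of a connected graph with $k$ edges. Let $b$ be its cycle rank and $c$ the number of pieces of positive genus. The genera of the pieces sum to $g-b$. At most $m/L$ pieces are planar leaves. Since $\sum(j-2)=2b-2$, the pieces with $(i,j)\ne(0,2)$ carry at most $6(b+c+m/L)$ marks in total.

Interpret each factor $(j-1)!$ as a cyclic order at a vertex, so that the graph becomes a map. There are at most $C^kb!$ rooted maps with $k$ edges and cycle rank $b$: record the contour of a spanning tree and the matching of the other half-edges. By (3.5), the sum over the genera is at most $g^{O(1)}C^c\,\Gamma(2g)A(\lambda_*)^{-2g}/(2b+2c)!$, apart from the factor $e^{2\eta g}\le C^k$.

By (6.1), the expected number of sets of $k$ disjoint short essential cycles is therefore at most
$$e^{o(m)}\lambda^{-C_Jk}\sum_{b,c}\frac{b!\,(C/\eta)^{6(b+c+m/L)}}{(2b+2c)!}.\tag{6.2}$$

Suppose $\theta<\frac12$. Then $\lambda$ is bounded below. For $L$ large in terms of $\eta$, (6.2) is at most $C_1^k$, where $C_1$ does not depend on $\eta$. But $\varepsilon m$ disjoint cycles would produce at least $(\varepsilon/\eta)^k$ such sets. Taking $\eta$ small and applying Markov's inequality proves the claim.

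Suppose $\theta=\frac12$. Every piece contains a vertex of $T$, so $b\ge k-f\ge k/2$. Then (6.2) is at most $e^{o(m\log m)}/\lfloor k/2\rfloor!$, which proves the claim. For the same reason, there are at most $f=o(m)$ disjoint cycles bounding discs. So all but an arbitrarily small proportion of the $r$-balls are trees, and the proposition holds in this case.

From now on $\theta<\frac12$.

**Step 2: upper tails for patterns.** A *pattern* $e$ is a rooted planar triangulation with one simple hole. Write $p(e)$ for its perimeter and $i(e)$ for its number of inner vertices. The pattern *occurs* at an oriented edge if $T$, rooted there, is obtained by gluing into the hole a map with a marked face, not necessarily simple. Let $N_e$ be the number of occurrences.

Let $W_{p_1,\dots,p_k}^g$ count maps of genus $g$ with $k$ rooted faces of the given degrees, all other faces being triangles, with weight $\lambda$ per vertex. The planar series $W_p^0$ are continuous on $[0,\lambda_c]$, and $W_0^0=\lambda$. Define $\tilde c_1=1$ and
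$$\tilde c_p=\tilde c_{p+1}+2\sum_{j=0}^{p-3}W_j^0\,\tilde c_{p-2-j}.\tag{6.3}$$
Deleting the root edge of the first face shows that $p\mapsto W_{p,p_2,\dots,p_k}^g$ satisfies (6.3) with an extra nonnegative term. Solve it as in (5.2). Induction gives $\tilde c_p>0$ and
$$W_{p,\dots,p}^g\le\tilde c_p^{\,k}\,W_{1,\dots,1}^g\le\tilde c_p^{\,k}\sum_{m'}\tau(m',g)\,(6m'+4k)^k\lambda^{m'+2-2g}.$$
The last bound removes the faces of degree one by the root transformation.

Put $\pi_\lambda(e)=\tilde c_{p(e)}\lambda^{i(e)}$. An occurrence of $e$ shares a triangle with at most $C_e$ others. So $T$ has at least $(N_e-C_ek)_+^k$ ordered $k$-tuples of occurrences with no common triangle. Erasing their interiors gives a map counted by $W_{p(e),\dots,p(e)}^g$. We use
$$(6m'+4k)^k\le(6m)^k\,e^{k(m'-m)/m+\eta k}$$
together with (4.8) and (6.1), and obtain
$$\mathbb E\,(N_e-C_ek)_+^k\le e^{o(m)}\big(6m\,e^\eta\,\pi_\lambda(e)\big)^k .$$
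Take $\eta$ small and apply Markov's inequality. For every $\delta>0$, the event $N_e>6m(\pi_{\lambda(\theta)}(e)+\delta)$ is exponentially unlikely.

**Step 3: conclusion.** Explore $T$ from the triangle to the right of an oriented edge. At each step, examine an unexplored side that is closest to the root in the dual. Either it leads to a new triangle, or it is glued to another unexplored side. In the second case it closes a dual cycle through the triangles discovered one at a time. If this cycle is essential, declare failure. Otherwise fill in the small planar hole.

After $9\cdot2^r$ successful steps, the resulting pattern determines the dual $r$-ball and belongs to a finite set $\mathcal E$. By (6.3), the weight $\pi_\lambda$ of a pattern is the sum of the weights of its one-step extensions, with arbitrary planar fillings. The initial triangle has weight $\tilde c_3=1$. Hence $\sum_{e\in\mathcal E}\pi_{\lambda(\theta)}(e)\le1$.

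A failure places a short essential cycle near the root, and the dual has bounded degree. By Step 1 we can therefore choose $L$ so that $\sum_{e\in\mathcal E}N_e\ge6m(1-\varepsilon)$ outside an exponentially unlikely event. With Step 2, this gives
$$\sum_{e\in\mathcal E}\Big|\frac{N_e}{6m}-\pi_{\lambda(\theta)}(e)\Big|\le3\varepsilon$$
outside such an event. So the empirical law of the $r$-balls concentrates exponentially. By the local limit theorem of [BL], its mean converges to the law of the $r$-ball of $\mathbb K_\theta$. ∎

*Proof of Theorem 4.* The case $g=0$ is in [CKM], so let $g\ge1$ and $m=f+2g-2$. The defect of the kernel is the sum of $\deg-3$ over its vertices. We use three facts from [CKM, §§2, 3.1 and 4.1], valid for all $f,g$.

1. Given its defect $j$, the kernel is uniform.
2. The probabilities of defects $j+1$ and $j$ have ratio $O\big(\sqrt{m^3/n}/(j+1)\big)$. So the defect is $o(m)$ in probability.
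3. For $j\le m/100$, the uniform law with defect $j$ is at most $C^j$ times the law obtained by contracting $j$ random edges of the dual of $T_{m,g}$.

Contracting $j$ edges changes only $O_r(j)$ of the $r$-balls. When $j=o(m)$, the factor $C^j$ is absorbed by the exponential bound of Proposition 11. By invariance under rerooting, the kernel converges locally to $\mathbb K_\theta$. It has $(3+o(1))m$ edges.

These two properties of the kernel are the only model-dependent inputs to the estimate of the size of the core in [CKM, §4.3] and to Steps 2–4 of [CKM, §6.2]. Those arguments give the convergence to $\mathfrak F_\theta$. ∎
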